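\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\tX}{{\tilde X}}
\newcommand{\tY}{{\tilde Y}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\bSpec}{\mathbf{Spec}}
\DeclareMathOperator{\depth}{depth}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
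\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conv}{Notational Convention}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Equivariant Macaulayfication]{Equivariant Macaulayfication and Cohen--Macaulay models of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a reduced scheme of finite type over a quasi-excellent ring, acted on by a flat affine group scheme of finite type. We prove that $X$ receives an equivariant projective birational morphism from a Cohen--Macaulay scheme. More generally, every reduced algebraic stack of finite type with quasi-affine diagonal has a Macaulayfication. For linear actions on quasi-projective schemes over a field, reducedness is not needed, and the smooth locus can be left untouched.

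We also study how canonical a Macaulayfication can be. An isolated singularity has one that is respected by every automorphism of its complete local ring. In contrast, we exhibit a scheme with a group action and a single non-Cohen--Macaulay point that cannot be repaired equivariantly at that point alone. Thus no Macaulayfication procedure for schemes can both preserve the Cohen--Macaulay locus and commute with smooth morphisms.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a scheme of finite type over a Noetherian ring $\Lambda$, and let $G$ be a flat affine group scheme of finite type over $\Lambda$ acting on $X$. We ask whether, for some dense invariant open set $U$, one can fill in the diagram
\[
\xymatrix{
*+{\;U\;} \ar@{^{(}.>}[r]\ar@{=}[d] & Y \ar@{.>}[d]^{\pi} \\
*+{\;U\;} \ar@{^{(}->}[r] & X
}
\]
with a Cohen--Macaulay $G$-scheme $Y$ in which $U$ is dense, and a projective equivariant morphism $\pi$. Such a $Y$ is an \emph{equivariant Macaulayfication} of $X$. One would like $U$ to be large, and one would like $Y$ to depend on as few choices as possible.

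Without the group, the problem is well understood. After work of Faltings~\cite{faltings} and Brodmann~\cite{brodmann}, it was solved by Kawasaki~\cite{kawasaki} when $\Lambda$ has a dualizing complex. \v Cesnavi\v cius~\cite{ces} extended this to all quasi-excellent schemes and showed that $U$ can be the whole Cohen--Macaulay locus, and MacBrough~\cite{macbrough} has recently constructed Macaulayfications that are normal. The centers blown up by Faltings, Kawasaki and \v Cesnavi\v cius are built from carefully chosen hypersurfaces. A group can prevent any such choice: the cone over a flag variety, for instance, has no invariant hypersurface at all.

Achar and Sage~\cite{as} took up the search for canonical and equivariant constructions in connection with Lusztig's conjecture on special pieces (since proved over $\mathbb{C}$ in~\cite{jlsy}). Their $S_2$-extension gives a canonical Macaulayfication whenever a \emph{finite} one exists~\cite[\S4]{as}, but that is a strong condition on $X$. For varieties in characteristic zero one can use canonical resolution of singularities~\cite{bm}. In positive and mixed characteristic, as far as we know, the equivariant problem has remained open for groups of positive dimension. Alterations~\cite{dejong} are no substitute here, since their equivariant version would already imply resolution of singularities for affine varieties (Remark~\ref{rmk:alterations}).

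In this paper we solve the equivariant problem, in the generality of algebraic stacks. A \emph{Macaulayfication} of a stack $\cX$ is a representable proper morphism from a Cohen--Macaulay stack to $\cX$ that has a relatively ample invertible sheaf and is an isomorphism over a dense open substack with dense preimage. We assume throughout that $\Lambda$ is \emph{CM-quasi-excellent}~\cite[Definition~1.2]{ces}. This class includes quasi-excellent rings, rings with a dualizing complex, and Dedekind domains. Put $S = \Spec\Lambda$. A \emph{hypersurface point} of an $S$-scheme is one near which the scheme is the zero scheme of one function on a smooth $S$-scheme. This notion is local in the smooth topology, and it includes the smooth points.

\begin{thm}\label{thm:main}
Let $\cX$ be an algebraic stack of finite type over $S$.
\begin{enumerate}
\item If $\cX$ is reduced and has quasi-affine diagonal, then it has a Macaulayfication.\label{it:reduced}
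\item Suppose that $\Lambda$ is a domain, that every irreducible component of $\cX$ dominates $S$, and that $\cX$ has affine stabilizers and enough locally free coherent sheaves. Then $\cX$, reduced or not, has a Macaulayfication.\label{it:linear}
\item If $\Lambda$ is a field or a Dedekind domain, the Macaulayfication in~\eqref{it:linear} can be chosen to be an isomorphism over all hypersurface points.\label{it:smooth}
\end{enumerate}
\end{thm}

The map $X \to [X/G]$ is flat with Cohen--Macaulay fibers, so a Macaulayfication of $[X/G]$ pulls back to an equivariant one of $X$. Over a field or a Dedekind domain, a linearized ample sheaf guarantees enough locally free sheaves~\cite{thomason}. We obtain:

\begin{cor}\label{cor:equiv}
Every reduced $G$-scheme $X$ of finite type over $S$ has an equivariant Macaulayfication. If $\Lambda$ is a field or a Dedekind domain, then every flat $G$-scheme of finite type with a linearized ample sheaf has one that is an isomorphism over the smooth locus.
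\end{cor}

In particular, every homogeneous space of a linear algebraic group has a projective Cohen--Macaulay equivariant compactification, in any characteristic.

The proof has three steps. First, we treat linear actions that preserve a complete flag. These give a tower of equivariant fibrations by curves, and after a blow-up of the base of such a fibration, $S_2$-extension produces a flat family of Cohen--Macaulay curves. Next, we treat one particular action with an open orbit, on the space of ``discs'' in affine space. Here the stabilizer is $\GL_m$, and there is in general no equivariant fibration by curves. We get around this by building a torsor under a triangular group $B$ on which all orbits have the same dimension, and thereby trading the given group for $B$. Finally, we show that an arbitrary $X$ becomes, after a blow-up, flat with Cohen--Macaulay fibers over a model of the space of discs, taken modulo change of coordinate in the disc. The last two steps are the main novelty.

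We then turn to the question of canonicity. Brodmann~\cite{brodmann} showed that a universal Macaulayfication need not exist, even when there is only one bad point. One can still ask for compatibility with all local symmetries.

\begin{thm}\label{thm:isolated}
Let $(R,\fm)$ be the complete local ring of an isolated singular point of a variety over an algebraically closed field $k$. There is an $\fm$-primary ideal that is stable under every $k$-automorphism of $R$ and whose blow-up is Cohen--Macaulay.
\end{thm}

Fixing one such ideal for each isomorphism class of $R$ gives a Macaulayfication of varieties with isolated singularities that commutes with all \'etale morphisms. Our last result shows that there is a limit to statements of this kind. In particular, ``hypersurface'' cannot be replaced by ``Cohen--Macaulay'' in Theorem~\ref{thm:main}\eqref{it:smooth}.

\begin{thm}\label{thm:counter}
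Let $k$ be algebraically closed of characteristic $0$, and let $G = \SL_2^3 \times \Gm^2$.
\begin{enumerate}
\item There is an irreducible affine $G$-scheme $X$ of dimension $5$, Cohen--Macaulay outside one point $x$, that receives no proper equivariant birational morphism from a Cohen--Macaulay scheme which is an isomorphism over $X \smallsetminus \{x\}$.
\item There is no Macaulayfication of $k$-schemes of finite type that is an isomorphism over the Cohen--Macaulay locus and commutes with smooth morphisms.
\end{enumerate}
\end{thm}

This $X$ is not reduced, and we do not know whether a reduced example exists. We also leave open whether equivariant Macaulayfications can be made normal, and whether Theorem~\ref{thm:isolated} extends to nonisolated singularities.

\section{Notation and Preliminaries}
\label{sect:prelim}

In Sections~\ref{sect:prelim}--\ref{sect:limits}, $\Lambda$ is a domain with fraction field $k$. Schemes are of finite type over $S$, apart from spectra of fields and local rings and base changes to them.

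\begin{conv}
A \emph{standard group} is a group scheme over $\Z$ whose underlying scheme is a product of affine spaces and groups $\GL_m$. Such a $G$ is smooth with geometrically integral fibers, and $\Z[G]$ is a free $\Z$-module. We use the same letter for its base change to $S$. Until Section~\ref{sect:isolated}, all acting group schemes over $S$ are standard. A \emph{modification} (or \emph{$G$-modification}) of an integral $G$-scheme is a proper birational equivariant morphism from an integral $G$-scheme, admitting a linearized relatively ample invertible sheaf.
\end{conv}

Modifications can be composed. Examples are the blow-up of a nonzero stable ideal, and the closure of the graph of an equivariant rational map to a projective scheme with a linearized ample sheaf. Polarized proper morphisms descend along torsors. So if $\tY \to Y$ is a $G$-equivariant torsor under a standard group $B$, every $(G \times B)$-modification of $\tY$ is the pull-back of a $G$-modification of $Y$.

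We will use three standard facts freely. A scheme that is flat over a Cohen--Macaulay base, with Cohen--Macaulay fibers, is Cohen--Macaulay. If a flat morphism to an integral scheme has generic fiber of pure dimension $d$, then so are all its nonempty fibers. Every specialization in a Noetherian scheme is realized by a morphism from the spectrum of a discrete valuation ring.

\begin{lem}\label{lem:homog}
Let $C$ be a scheme of finite type over an algebraically closed field, with an action of an algebraic group whose orbits all have dimension at least $\dim C$. Then $C$ is Cohen--Macaulay.
\end{lem}
\begin{proof}
The non-Cohen--Macaulay locus is closed and stable, and it contains no generic point. Its dimension is thus too small for it to contain an orbit.
\end{proof}

The next lemma is what makes our blow-ups equivariant.

\begin{lem}\label{lem:average}
Let $Y$ be an integral $G$-scheme. Suppose that certain dominant morphisms $f: T \to Y$, with $T$ integral, are called \emph{good}, subject to the following conditions.
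\begin{enumerate}
\item If $f$ is good and $T' \to T$ is a dominant morphism of integral schemes, then $T' \to Y$ is good. The converse holds if $T' \to T$ is flat and surjective.
\item If $g \in G(T)$, and $f$ and $g \cdot f$ are both dominant, then one is good if and only if the other is.
\end{enumerate}
If the blow-up of some nonzero ideal $I$ is good, then so is the blow-up of some nonzero $G$-stable ideal.
\end{lem}
\begin{proof}
Let $a,p: G \times Y \to Y$ be the action and the projection; we write $a^*I$ for the inverse image ideal. Expand the local sections of $a^*I \subset \Z[G] \otimes \cO_Y$ in a basis of $\Z[G]$, and let $I^\sharp \supset I$ be the ideal generated by the coefficients. This is the smallest ideal with $a^*I \subset p^*I^\sharp$.

The formation of coefficient ideals commutes with base change. Hence, if we pull $I$ back by $(g,h,y) \mapsto ghy$ and take coefficients with respect to $g$, we get $a^*I^\sharp$. That pull-back is also the pull-back of $a^*I$ by $(g,h,y) \mapsto (gh,y)$, so it lies in the ideal generated by $I^\sharp$. Therefore $a^*I^\sharp \subset p^*I^\sharp$, which means that $I^\sharp$ is stable.

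Let $Y'$ be the blow-up of $I^\sharp$. On $G \times Y'$, the pull-back of $a^*I$ is the product of the invertible ideal $I^\sharp\cO$ and an ideal $I_1$ whose coefficients generate $\cO_{Y'}$. Thus $I_1$ is nonzero on every fiber of $G \times Y' \to Y'$. These fibers are reduced, so the open set $\Omega$ where $I_1$ is the unit ideal maps onto $Y'$. The action map $\Omega \to Y$ factors through the blow-up of $I$, so it is good. By~(2) the projection $\Omega \to Y$ is good, and by~(1) so is $Y' \to Y$.
\end{proof}

Let $T \to Y$ be a dominant morphism of integral schemes. The \emph{strict transform} of a $Y$-scheme $F$, or of a coherent sheaf on $F$, is obtained by pulling back to $T$ and dividing out the $\cO_T$-torsion. We say that $T$ \emph{flattens} $F$ if the strict transform is flat over $T$. By the theorem of Raynaud and Gruson~\cite[I.5.2.2]{rg}, some blow-up of $Y$ does so, and it can be taken to be an isomorphism over any given dense open set over which $F$ is already flat. The same holds for coherent sheaves, and also when $F$ is an algebraic space, by passing to an \'etale cover.

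\begin{cor}\label{cor:flatten}
If $F \to Y$ is equivariant, then the blow-up of some nonzero stable ideal flattens $F$.
\end{cor}
\begin{proof}
A flat strict transform stays flat, and hence torsion-free, under dominant base change. Strict transforms commute with flat base change. So Lemma~\ref{lem:average} applies.
\end{proof}

\section{$S_2$-Extension in Families of Curves}
\label{sect:curves}

The idea of fibering by curves is de Jong's~\cite{dejong}, and it was applied to Macaulayfication by H\o nsen~\cite{honsen}, using his proper moduli space of Cohen--Macaulay curves. The nonequivariant content of this section is due to H\o nsen; see also~\cite{kollar}. We give a direct argument that makes the equivariance evident.

\begin{prop}\label{prop:curves}
Let $C \to Y$ be a proper equivariant morphism of integral $G$-schemes, with a relatively ample invertible sheaf and with generic fiber of dimension $1$. There are modifications $Y' \to Y$ and $C' \to C$, and an equivariant $Y$-morphism $C' \to Y'$ that is flat with Cohen--Macaulay fibers.
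\end{prop}
\begin{proof}
By Corollary~\ref{cor:flatten} we may assume that $C \to Y$ is flat. Let $C^\circ \subset C$ be the stable open set where the fibers are Cohen--Macaulay. Its complement $Z$ is finite over $Y$ and misses the generic fiber.

Let $T \to Y$ be dominant, with $T$ integral. Call a coherent sheaf on $C_T$, or on $\PP^1_T$, \emph{pure} if it is flat over $T$ and its fibers have no nonzero subsheaves of finite support. If $\cN$ is pure and $z$ is a closed point of the fiber over a nongeneric point $t$, then
\[
\depth \cN_z = \depth \cO_{T,t} + \depth (\cN \otimes \kappa(t))_z \ge 2.
\]
So $\cN$ is the direct image of its restriction to the complement of any closed set that is finite over $T$ and misses the generic fiber.

Let $j: C^\circ_T \to C_T$ be the inclusion, and call $T$ good if $j_*\cO$ is coherent and pure. By the preceding paragraph, this is the same as asking that $\cO_{C^\circ_T}$ have some pure extension. Hence goodness is preserved by dominant base change. It descends along flat surjections because $j_*$ commutes with flat base change. Thus the conditions of Lemma~\ref{lem:average} hold.

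We claim that some blow-up is good. This is a local question on $Y$, since ideals on the members of a finite open cover can be extended to $Y$ and multiplied together. On a given fiber, a high power of the ample sheaf has two sections without common zeros. After shrinking $Y$, they lift and define a finite morphism $\phi: C \to \PP^1_Y$, with $Y$ affine. The sheaf $\cM = \phi_*\cO_C$ is locally free outside $\phi(Z)$. Dualizing a surjection from a vector bundle onto $\cM^\vee$, we get a map $\cM \to \cE$ to a vector bundle that is a subbundle inclusion outside $\phi(Z)$.

Let $T$ be a blow-up that flattens the cokernel of this map, and let $\cN$ be the kernel of the surjection from $\cE_T$ to the strict transform of the cokernel. Then $\cN$ is flat over $T$ and its fibers are subsheaves of those of $\cE_T$, so it is pure. It agrees with $\cM_T$ outside $\phi(Z)_T$, and hence it is the direct image of $\cM_T$ from that open set. The structure sheaf of $C^\circ_T$ has depth at least $2$ at its points over $\phi(Z)_T$, so this direct image is $\phi_*j_*\cO$. Thus $j_*\cO$ is coherent and pure, proving the claim.

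Lemma~\ref{lem:average} now gives a good modification $Y'$. The sheaf of algebras $j_*\cO$ on $C_{Y'}$ is equivariant, and we put $C' = \bSpec j_*\cO$. Its fibers over $Y'$ are curves without embedded points. It is integral, because it is flat over $Y'$ and has the same generic fiber as $C$.
\end{proof}

When $Y'$ is Cohen--Macaulay, $C'$ is the $S_2$-extension of $C^\circ_{Y'}$ in the sense of~\cite{as}.

\begin{thm}\label{thm:triangular}
Suppose that $G$ acts linearly on $\A^r_S$ and preserves the kernels of the coordinate projections $\A^r \to \A^i$ for $0 \le i \le r$. Then every modification $W$ of the projective closure $\PP^r_S$ has a Cohen--Macaulay modification.
\end{thm}
\begin{proof}
If $r = 0$, the action on $W$ is trivial, and we apply~\cite[Theorem~1.6]{ces}: every CM-quasi-excellent Noetherian scheme receives a projective birational morphism from a Cohen--Macaulay scheme. (If $\Lambda$ is a field or a Dedekind domain, then $W = S$ and nothing is needed.)

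For $r > 0$, let $C$ be the closure of the graph of the equivariant rational map $W \dashrightarrow \PP^{r-1}_S$. Apply Proposition~\ref{prop:curves} to $C \to \PP^{r-1}_S$, obtaining $C' \to Y'$. By induction, $Y'$ has a Cohen--Macaulay modification $Y''$. Then $C' \times_{Y'} Y''$ is Cohen--Macaulay and integral, and it is a modification of $W$.
\end{proof}

\section{The Space of Discs}
\label{sect:discs}

Let $H = \GL_m$, and let $V = \A^n$ be a representation of $H$ defined over $\Z$. (We allow $m = 0$.) Put $\D = V_S \times \A^1$. We think of a point $(y,s) \in \D$ as the parametrized disc $u \mapsto y + su$. Let $G$ be the standard group of triples $(h,u,a) \in H \times V \times \Gm$, acting on $\D$ by
\[
(h,u,a) \cdot (y,s) = (hy + su,\ as).
\]
Then $G = H \ltimes \Gamma$, where $\Gamma = \Gm \ltimes V$ acts simply transitively on the open set $\D^\circ = \{s \ne 0\}$, and $H$ is the stabilizer of $(0,1)$. We identify $\D^\circ$ with $\Gamma_S$.

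\begin{lem}\label{lem:open-orbit}
Every modification $Y \to \D$ is an isomorphism over $\D^\circ \times_S S^\circ$ for some dense open $S^\circ \subset S$. If $\Lambda$ is a field or a Dedekind domain, one can take $S^\circ = S$.
\end{lem}
\begin{proof}
The part of $Y$ over $\D^\circ$ is $\Gamma \times S'$, where $S'$ is the preimage of the section $(0,1)$. The scheme $S'$ is integral, and it is proper and birational over $S$.
\end{proof}

\begin{thm}\label{thm:discs}
Every $G$-modification $Y$ of $\D$ has a Cohen--Macaulay $G$-modification.
\end{thm}

The difficulty is that stabilizers on the boundary of $Y$ may be larger than $H$. The next proposition removes the excess by passing to a torsor. Its proof is a version in families of Chevalley's description of a subgroup as the stabilizer of a line. For generically free actions in characteristic zero, Reichstein and Youssin~\cite{ry} showed that blowing up makes all stabilizers solvable. The proposition says that something similar holds modulo the generic stabilizer.

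\begin{prop}\label{prop:torsor}
After replacing $Y$ by a modification, there is a $G$-equivariant torsor $\tY \to Y$ under the upper triangular subgroup $B$ of some $\GL_e$, with the following properties.
\begin{enumerate}
\item It has a $G$-equivariant section over $\D^\circ_k$.
\item In the geometric fibers of $\tY \to S$, every $G$-orbit has dimension at least $n+1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $K$ be the function field of $Y$, and let $\sigma \in \Gamma(K)$ be the generic point. Its stabilizer is $H' = \sigma H_K \sigma^{-1} \subset G_K$. Choose a blow-up $Y_1 \to Y$ such that the closure $\bar H$ of $H'$ in $G \times Y_1$ is flat over $Y_1$. The fibers of $\bar H$ have dimension $m^2$.

Let $G$ act on $\Z[G]$ by right translation. Since $G \times Y_1$ is Noetherian, there is a stable saturated submodule $M \subset \Z[G]$ of finite rank such that the ideal of $\bar H$ is generated by its intersection with $M \otimes \cO_{Y_1}$. Let $J_K \subset M_K$ be the subspace of functions vanishing on $H'$, and let $q$ be its dimension. The line $\bigwedge^q J_K$ is stable under $H'$. The projection $G \to H$ identifies $H'$ with $\GL_{m,K}$, so $H'$ acts on this line by a character $\det^j$. Put
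\[
L = \textstyle\bigwedge^q M \otimes \det^{-j}.
\]
This is a representation of $G$, and $\bigwedge^q J_K \subset (L_K)^{H'}$.

Choose a basis $v_1, \ldots, v_e$ of $(L_k)^H$. Then $\gamma \mapsto (\gamma v_1, \ldots, \gamma v_e)$ is a $G$-equivariant morphism from $\D^\circ_k = \Gamma_k$ to the scheme of linearly independent $e$-tuples in $L$. That scheme is a $B$-torsor over the projective scheme of flags $F_1 \subset \cdots \subset F_e \subset L$, with $F_i$ of rank $i$. Replace $Y$ by the closure of the graph of the resulting rational map to the flag scheme, and let $\tY$ be the pull-back of the torsor. Property~(1) holds by construction. Note that $F_e$ is now a subbundle of $L \otimes \cO_Y$ with generic fiber $(L_K)^{H'}$.

To prove~(2), take a geometric point of $\tY$ lying over $y \in Y$. Let $\fo$ be a valuation ring of $K$ dominating $\cO_{Y,y}$, and work over an algebraically closed field $\kappa$ containing both its residue field and the field of the geometric point. The module $J_\fo = J_K \cap M_\fo$ is a direct summand of $M_\fo$. Let $J_\kappa \subset M_\kappa$ be its reduction. Since $F_e$ is a subbundle, it contains $\bigwedge^q J_\fo$ over $\fo$, and so its fiber at $y$ contains $\bigwedge^q J_\kappa$.

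Suppose that $g \in G(\kappa)$ fixes our point of $\tY$. Then $g$ fixes that fiber of $F_e$ pointwise, so it preserves $J_\kappa$. Every element of $J_\fo$, and hence of $J_\kappa$, vanishes at the identity. Therefore
\[
f(g) = (g \cdot f)(1) = 0 \qquad\text{for all $f \in J_\kappa$.}
\]
By properness, $\Spec \fo$ maps to $Y_1$. By the choice of $M$, the space $J_\kappa$ contains generators of the ideal of the corresponding fiber of $\bar H$. So $g$ lies in this fiber. The stabilizer thus has dimension at most $m^2$, while $G$ has dimension $m^2 + n + 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discs}]
Let $\tY \to Y$ be as in Proposition~\ref{prop:torsor}. The group $B$ is open in the space $\A^r$ of upper triangular matrices. It acts on this space linearly by right multiplication, preserving a complete flag spanned by matrix units. Let $G$ act trivially on $\A^r$ and $\PP^r_S$.

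The section in Proposition~\ref{prop:torsor}(1) identifies the part of $\tY$ over $\D^\circ_k$ with $\D^\circ_k \times B$, where $G$ acts on the first factor only. The second projection is a dominant $(G \times B)$-equivariant rational map $\tY \dashrightarrow \PP^r_S$ whose generic fiber has dimension $n+1$. Take the closure of its graph and apply Corollary~\ref{cor:flatten}. We get $(G \times B)$-modifications $\tY' \to \tY$ and $W \to \PP^r_S$, and a flat equivariant morphism
\[
\psi: \tY' \to W.
\]
The group $G$ acts trivially on $W$, so it acts on the geometric fibers of $\psi$, which have dimension $n+1$. Its orbits there have dimension at least $n+1$, because this is true of their images in $\tY$. By Lemma~\ref{lem:homog}, the fibers of $\psi$ are Cohen--Macaulay.

By Theorem~\ref{thm:triangular}, $W$ has a Cohen--Macaulay modification $W'$. Then $\tY' \times_W W'$ is a Cohen--Macaulay $(G \times B)$-modification of $\tY$. It descends to a $G$-modification of $Y$, which is again Cohen--Macaulay.
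\end{proof}

\section{Intersections with Small Discs}
\label{sect:limits}

We keep the notation of Section~\ref{sect:discs}. Let $X \subset V_S$ be an $H$-stable closed subscheme, all of whose irreducible components dominate $S$. In this section we relate $X$ to $\D$ by intersecting it with discs.

Let $\fo \supset \Lambda$ be a discrete valuation ring, let $y \in X(\fo)$, and let $s \in \fo$ be a nonzero nonunit. Let $X_{y,s} \subset V_\fo$ be the scheme $\{u \mid y + su \in X\}$ with its $\fo$-torsion divided out. We call its closed fiber the \emph{limit} of $X$ at $(y,s)$. Its formation commutes with extensions of discrete valuation rings.

\begin{rmk}\label{rmk:intrinsic}
The coordinate ring of $X_{y,s}$ is generated over $\fo$ by the elements $(f - f(y))/s$, where $f$ runs over all functions on $X$. So $X_{y,s}$ does not depend on the embedding. It is a dilatation, as in N\'eron's smoothening process~\cite[Chapter~3]{blr}. In the generically smooth case, Lemma~\ref{lem:depth} below is a uniform form of that process.
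\end{rmk}

\begin{defn}
A closed subscheme $C$ of $V$ over a field is \emph{elementary} if, after some field extension, either
\begin{enumerate}
\item $C$ is the zero scheme of one polynomial on a linear subspace, or
\item $C$ is stable under translation by a linear subspace of dimension at least $\dim C$.
\end{enumerate}
An open set $U \subset X$ is \emph{tame} if it is flat over $S$ with Cohen--Macaulay fibers, and the limit at $(y,s)$ is elementary whenever $y \in U(\fo)$.
\end{defn}

\begin{lem}\label{lem:elementary}
Elementary schemes are Cohen--Macaulay. In a flat family of closed subschemes of $V$, every specialization of an elementary fiber is elementary.
\end{lem}
\begin{proof}
The first assertion is clear in case~(1), and follows from Lemma~\ref{lem:homog} in case~(2). For the second, we may assume that the base is a discrete valuation ring, and that the subspace and the polynomial are defined over its fraction field. The family is the schematic closure of its generic fiber, and the closure of the subspace is a direct summand. In case~(1), the family is cut out in this summand by a multiple of the polynomial that is primitive or zero. In case~(2), it is stable under translation by this summand.
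\end{proof}

\begin{lem}\label{lem:tame}
The largest tame open subset of $X$ is $H$-stable and dense. It contains every hypersurface point at which $X$ is flat over $S$.
\end{lem}
\begin{proof}
A union of tame open sets is tame. If $U$ is tame, so is its image under the action map, because an $\fo$-point of the image lifts to $H \times U$ after an extension of $\fo$. This proves stability.

Let $x$ be a hypersurface point. The first homology of the naive cotangent complex of $X/S$ with coefficients in $\kappa(x)$ has dimension at most $1$, and it can be computed from any embedding. So near $x$, the scheme $X$ is cut out in $V_S$ by polynomials $g_1, \ldots, g_c, f$, where the $g_i$ have independent differentials. Its fibers over $S$ are Cohen--Macaulay there. Let $y$ be an $\fo$-point of this neighborhood, and localize $V_\fo$ along its closed fiber. The polynomials $g_i(y+su)/s$ have coefficients in $\fo$ and reduce to independent linear forms. They define a flat $\fo$-scheme whose closed fiber is a linear subspace. On this scheme, $f(y+su)$ is either zero, or a power of the uniformizer times a function $f'$ with nonzero reduction. In the latter case the zero scheme of $f'$ is flat, and so it agrees with $X_{y,s}$. In both cases the limit is elementary.

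It remains to prove density. After shrinking $S$, we may assume that $X$ is flat over $S$. Its fibers are Cohen--Macaulay on a dense open set. Let $X_0 = X_{\mathrm{red}}$, and let $\Delta \subset X_0 \times \A^1 \times V$ be the schematic closure of
\[
\{(y,s,u) \mid s \ne 0,\ y + su \in X\}.
\]
The divisor $\Delta_0 = \{s = 0\}$ is flat over a dense open set $U_0 \subset X_0$. By the local criterion for flatness, $\Delta$ is then flat over $U_0 \times \A^1$. So for $y \in U_0(\fo)$, the scheme $X_{y,s}$ is a pull-back of $\Delta$, and the limit is a fiber of $\Delta_0$.

By Lemma~\ref{lem:elementary}, it is enough to consider the fiber of $\Delta_0$ over a geometric generic point $\eta \in X_0(\Omega)$. This is the tangent cone of $X_\Omega$ at $\eta$. At that point $(X_\Omega)_{\mathrm{red}}$ is smooth and $X_\Omega$ is normally flat along it, since both conditions hold on a dense open subset of $X_{\bar k}$. Normal flatness along a smooth subscheme implies that the tangent cone is stable under translation by the tangent space of that subscheme~\cite[Chapter~II]{hironaka}. Here the cone and the tangent space have the same dimension, so the cone is elementary.
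\end{proof}

Now fix a dense, $H$-stable, tame open set $U \subset X$. Let $I \subset \cO_X$ be the ideal of its reduced complement. A disc that is small compared with its distance from the complement behaves like a disc in $U$:

\begin{lem}\label{lem:depth}
For all sufficiently large $N$, the following holds:
\begin{equation}\label{eqn:small}
\text{the limit at $(y,s)$ is Cohen--Macaulay whenever $I(y)^N = s\fo$.}
\end{equation}
Here $I(y) \subset \fo$ is the ideal generated by the values at $y$ of the elements of $I$.
\end{lem}
\begin{proof}
Let $F = \{(y,s,u) \mid y + su \in X\} \subset \D \times V$. Choose a blow-up $\D_1 \to \D$ that is an isomorphism over $\D^\circ_k$ and flattens $F$, and let $F_1 \subset \D_1 \times V$ be the strict transform. Let $T \subset \D_1$ be the schematic closure of $(X \times \Gm)_k$. It is proper over $X \times \A^1$. The pairs $(y,s)$ considered above correspond exactly to the $\fo$-points of $T$ with generic point in $(X \times \Gm)_k$ and closed point in $\{s = 0\}$. The pull-back of $F_1$ along such a point is flat, so it is $X_{y,s}$.

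Every point of $T$ at which $s = 0$ and $y \in U$ is the closed point of such an $\fo$-point, so the fiber of $F_1$ there is elementary. By Lemma~\ref{lem:elementary}, the same holds on the closure $\Sigma$ of this set of points. On $T \smallsetminus \Sigma$, the ideal $I$ vanishes wherever $s$ does, so $I^c\cO \subset s\cO$ there for some $c$.

Let $N > c$, and suppose that $I(y)^N = s\fo$. Since $s$ is a nonzero nonunit, $I(y)^c \not\subset s\fo$. So the closed point of the corresponding $\fo$-point lies in $\Sigma$, and the limit is elementary.
\end{proof}

Fix $N \ge 2$ satisfying~\eqref{eqn:small}. Let $X^+$ be the blow-up of $X$ along $I$, and let $\tX \to X^+$ be the $\Gm$-torsor of generators of the invertible ideal $I^N\cO_{X^+}$. The tautological generator is a function $s$ on $\tX$. Together with the map $y: \tX \to X \subset V_S$, it defines an $(H \times \Gm)$-equivariant morphism $\iota = (y,s): \tX \to \D$. Inducing up to $G$, we obtain a $G$-equivariant morphism
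\[
\Phi = G \times^{H \times \Gm} \tX \simeq V \times \tX \to \D,
\qquad
(u,p) \mapsto (y(p) - s(p)u,\ s(p)).
\]
The part of $\Phi$ over $\D^\circ$ is $U \times_S \D^\circ$.

\begin{prop}\label{prop:fibers}
Let $\D' \to \D$ be a $\Gamma$-modification that flattens $\Phi$, and let $\Phi'$ be the strict transform. The fibers of $\Phi' \to \D'$ are Cohen--Macaulay.
\end{prop}
\begin{proof}
Over $\D^\circ$ this follows from the tameness of $U$. Consider a point of $\Phi'$ at which $s = 0$. By flatness, it is the closed point of an $\fo$-point whose generic point lies over the generic point of $\D'$. Translating by an element of $V(\fo)$, we may assume that $u = 0$. The image in $\D(\fo)$ is then a pair $(y,s)$ with $y \in X(\fo)$ and $I(y)^N = s\fo$. The pull-back $\Phi'_\fo$ of $\Phi'$ along $\Spec \fo \to \D'$ is flat, so it is $\Phi \times_\D \Spec \fo$ with its torsion divided out.

By the universal property of the blow-up, a point of $\Phi'_\fo$ with values in a flat $\fo$-scheme is the same as a point $u$ of $X_{y,s}$ for which the ideal $I(y+su)$ is invertible and has $N$th power $(s)$. Write $I(y) = \epsilon\fo$. Since $\epsilon^2$ divides $s$, we have $f(y+su) \equiv f(y) \pmod{\epsilon^2}$ for every function $f$ on $X$. Hence $I(y+su) \subset (\epsilon)$ on $X_{y,s}$, and the condition above says that equality holds. Taking $f \in I$ with $f(y)$ a generator of $\epsilon\fo$, we see that equality does hold along the closed fiber. Thus $\Phi'_\fo$ is an open subscheme of $X_{y,s}$ containing the closed fiber, and~\eqref{eqn:small} applies.
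\end{proof}

\section{Macaulayfication of Stacks}
\label{sect:stacks}

We can now prove Theorem~\ref{thm:main}. We begin with its last two parts.

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:linear} and~\eqref{it:smooth}]
By the theorem of Totaro and Gross~\cite{totaro,gross}, a Noetherian stack with affine stabilizers and enough locally free sheaves has the form $[X/H]$, with $X$ quasi-affine and $H = \GL_m$. Finitely many functions on $X$ define an immersion in an affine space over $S$. They lie in a finitely generated $H$-stable $\Z$-submodule of $\Gamma(X,\cO_X)$, and this is a quotient of a representation that is free of finite rank over $\Z$~\cite[\S2.2]{serre}. So $X$ is equivariantly immersed in some $V_S$. It suffices to treat its schematic closure, so we may assume that we are in the setting of Section~\ref{sect:limits}. Take $U$ to be the largest tame open set.

By Corollary~\ref{cor:flatten} and Theorem~\ref{thm:discs}, there is a Cohen--Macaulay $G$-modification $\D'$ of $\D$ that flattens $\Phi$. By Proposition~\ref{prop:fibers}, the strict transform $\Phi'$ is Cohen--Macaulay. It is a $G$-stable closed subscheme of
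\[
\Phi \times_\D \D' \simeq G \times^{H \times \Gm} (\tX \times_\D \D').
\]
Hence $\Phi' \simeq V \times \tY$ for an $(H \times \Gm)$-stable closed subscheme $\tY \subset \tX \times_\D \D'$, and $\tY$ is Cohen--Macaulay. It is proper over $\tX$ and has a linearized relatively ample sheaf. It therefore descends to a Cohen--Macaulay $H$-scheme $Y$ with the same properties over $X^+$, and hence over $X$.

The preimage of $U$ in $Y$ is dense, because $\Phi'$ is flat over $\D'$. With $S^\circ$ as in Lemma~\ref{lem:open-orbit}, the morphism $Y \to X$ is an isomorphism over $U \times_S S^\circ$. So $[Y/H] \to [X/H]$ is a Macaulayfication.

If $\Lambda$ is a field or a Dedekind domain, then $S^\circ = S$. Moreover, near a hypersurface point $X$ has no embedded components, so it is flat over $S$. All hypersurface points thus lie in $U$, by Lemma~\ref{lem:tame}.
\end{proof}

For the remaining part we need a form of Chow's lemma. (Results of this kind for stacks have also been announced by Rydh.) Recall that a coherent sheaf on an integral stack becomes locally free modulo torsion after a suitable Fitting ideal is blown up~\cite[I.5.4]{rg}.

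\begin{lem}\label{lem:chow}
Let $\cX$ be an integral stack of finite type over $S$, with quasi-affine diagonal. After a sequence of blow-ups, $\cX \simeq [W/G]$, where $G$ is a product of two general linear groups, and $W$ is an integral algebraic space with a dense stable open subspace that is a quasi-affine scheme.
\end{lem}
\begin{proof}
Let $p: T \to \cX$ be a smooth surjection from an affine scheme. It is a quasi-affine morphism of finite type, and $p_*\cO_T$ is the union of its coherent subsheaves~\cite[15.4]{lmb}. For one such subsheaf $\cE$, the map $T \to \bSpec \operatorname{Sym} \cE$ is an immersion. Blow up, pull $T$ back, and replace $\cE$ by its pull-back modulo torsion, so that $\cE$ becomes locally free. Since $p$ is flat, the torsion maps to zero in $p_*\cO_T$, and we still have an immersion. The automorphism group scheme of a geometric point of $\cX$ acts freely on the nonempty fiber of $p$, because $T$ is a scheme. So it acts faithfully on the fiber of $\cE$. The frame bundle of $\cE$ thus has trivial stabilizers, and is an algebraic space.

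A Noetherian stack with affine stabilizers is stratified by quotients of quasi-affine schemes by general linear groups~\cite[Proposition~2.6]{hr}. So on a dense open substack there is a vector bundle with quasi-affine frame bundle. Extend it to a coherent sheaf, and blow up again to make the extension a vector bundle $\cF$. Let $W$ be the fiber product of the frame bundles of $\cE$ and $\cF$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:reduced}]
Passing to the disjoint union of the irreducible components, we may assume that $\cX$ is integral. Replacing $\Lambda$ by a quotient, we may assume that $\Lambda$ is a domain and that $\cX$ dominates $S$. By Lemma~\ref{lem:chow}, we may then take $\cX = [W/G]$.

Embed the quasi-affine open subspace of $W$ in a representation as above, and let $\bar W$ be its closure in the projective completion. Take the closure of the graph of $W \dashrightarrow \bar W$ and apply Corollary~\ref{cor:flatten}. This gives modifications $W' \to W$ and $\bar W' \to \bar W$, and a flat birational equivariant morphism $W' \to \bar W'$. Its fibers have dimension $0$, so they are Cohen--Macaulay.

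The scheme $\bar W'$ has a linearized ample sheaf, so $[\bar W'/G]$ has enough locally free sheaves~\cite{thomason}. By part~\eqref{it:linear}, $\bar W'$ has a Cohen--Macaulay modification $\bar W''$. Then $W' \times_{\bar W'} \bar W''$ is a Cohen--Macaulay modification of $W$, and its quotient by $G$ is a Macaulayfication of $\cX$.
\end{proof}

\begin{rmk}\label{rmk:alterations}
Let $X$ be an affine variety over an algebraically closed field, let $H$ be trivial, and let $U$ be the smooth locus. The proofs in Section~\ref{sect:limits} show that the limits in~\eqref{eqn:small} are linear subspaces, so $\Phi' \to \D'$ is smooth. Suppose that $\D'$ had a $\Gamma$-equivariant projective alteration by a smooth variety. Since $\Gamma$ acts simply transitively on $\D^\circ$, that alteration would be birational, and the construction above would turn it into a resolution of singularities of $X$. So an equivariant version of de Jong's theorem, even for the solvable groups $\Gamma$ alone, would resolve all affine varieties.
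\end{rmk}

\section{Isolated Singularities}
\label{sect:isolated}

The automorphism group $\Theta$ of a complete local ring is not algebraic. However, it acts on discs of a fixed depth $N$ through an algebraic group, and this is enough for our purposes.

\begin{proof}[Proof of Theorem~\ref{thm:isolated}]
Let $R$ be the completion of an affine variety $X$ at its only singular point $x$. We apply Section~\ref{sect:limits} with trivial group, with $U = X \smallsetminus \{x\}$, and with $I = \fm$ the ideal of $x$. Choose linearly independent generators of $k[X]$ lying in $\fm$. Take $N \ge 2$ so large that~\eqref{eqn:small} holds and these generators are independent modulo $\fm^N$. Complete them to elements of $\fm$ that give a basis of $\fm/\fm^N$, and use these to embed $X$ in $V = (\fm/\fm^N)^*$. By Remark~\ref{rmk:intrinsic}, condition~\eqref{eqn:small} still holds, so Proposition~\ref{prop:fibers} applies to this embedding.

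Regard each $\theta \in \Theta$ as an automorphism of $\Spec R$, and let $\bar\theta$ be the induced element of $\GL(V)$. Let $H$ now denote the Zariski closure of the image of $\Theta$. Then $G = H \ltimes \Gamma$ acts on $\D$, although $H$ need not preserve $X$.

Use a subscript $R$ for base change along $\Spec R \to X$. The group $\Theta$ acts on $\tX_R$ and fixes $s$. We have $y \circ \theta \equiv \bar\theta y$ modulo $\fm^N$, and $s$ generates $\fm^N\cO_\tX$. Hence
\begin{equation}\label{eqn:theta}
y \circ \theta = \bar\theta y + s u_\theta
\end{equation}
for a morphism $u_\theta: \tX_R \to V$. So $(u,p) \mapsto (\bar\theta u + u_\theta(p), \theta p)$ is an automorphism of $\Phi_R$ covering the automorphism $\bar\theta$ of $\D$.

The map $\Phi_R \to \Phi$ is flat, and its image contains every point at which $s = 0$. Elsewhere $\Phi$ is already flat over $\D$. So a blow-up of $\D$ flattens $\Phi$ if and only if it flattens $\Phi_R$. Let $\fa$ be a nonzero $\Gamma$-stable ideal whose blow-up flattens $\Phi$. Then each $\bar\theta\fa$ has the same property. The sum $\fa'$ of these ideals is $G$-stable. Its blow-up is covered by open sets on which $\fa'\cO$ is generated by a single $\bar\theta\fa$, so it too flattens $\Phi$.

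By Corollary~\ref{cor:equiv}, the blow-up of $\fa'$ has a $G$-equivariant Macaulayfication $\D'$, with a linearized ample sheaf $\cL$. As in Section~\ref{sect:stacks}, the strict transform of $\Phi$ over $\D'$ gives a Cohen--Macaulay modification $Y$ of $X$ that is an isomorphism over $U$.

It remains to write $Y$ as the blow-up of a $\Theta$-stable ideal. On $\D^\circ$, the sheaf $\cL$ has a $\Gamma$-invariant trivialization, unique up to a scalar. This identifies $H^0(\D',\cL^j)$ with a $G$-stable fractional ideal of $k[\D]$. Taking $j$ large and multiplying by a power of $s$, we find that $\D'$ is the blow-up of a $G$-stable ideal $\fb$ containing a power of $s$. The ideal $\iota^*\fb$ on $\tX$ is $\Gm$-stable, so it comes from an ideal $\fc$ on $X^+$ that is trivial over $U$, and $Y$ is the blow-up of $\fc$. By~\eqref{eqn:theta} and the $G$-stability of $\fb$, the ideal $\fc_R$ is $\Theta$-stable.

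For large $j$, the module $\fd = H^0(X^+, \fm^j\fc)$ is an $\fm$-primary ideal of $k[X]$ that generates $\fm^j\fc$. Then $\fm\fd R$ is $\Theta$-stable, and its blow-up is $Y_R$. This scheme is Cohen--Macaulay, since its complete local rings at closed points are complete local rings of $Y$.
\end{proof}

\section{An Obstruction to Preserving the Cohen--Macaulay Locus}
\label{sect:counter}

In this section, $k$ is algebraically closed of characteristic $0$. We put $\fo = k[t]_{(t)}$ and $K = k(t)$. The example rests on a homogeneous vector bundle whose cohomology jumps in every homogeneous degeneration.

Let $P = (\PP^1)^3$, with its transitive action of $G_0 = \SL_2^3$. Let $\cL_i$ be the pull-back of $\cO(-2)$ from the $i$th factor, and let $\cL_{ij} = \cL_i \otimes \cL_j$ for $i \ne j$. The only nonzero cohomology groups of these bundles are $H^1(\cL_i) \simeq k$ and $H^2(\cL_{ij}) \simeq k$. The Euler sequence on the $j$th factor gives an equivariant extension of $\cL_i$ by $\cL_{ij}$. By the K\"unneth formula, its connecting map $H^1(\cL_i) \to H^2(\cL_{ij})$ is an isomorphism. Taking multiples of these six classes, we get a $G_0$-equivariant extension
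\[
0 \to \cL_{12} \oplus \cL_{23} \oplus \cL_{13} \to \cE \to \cL_1 \oplus \cL_2 \oplus \cL_3 \to 0
\]
on $P \times \Spec k[t]$ whose connecting map has the matrix
\[
\delta = \begin{pmatrix} 1 & 1 & 0 \\ 0 & 1 & 1 \\ t-1 & 0 & 1 \end{pmatrix},
\qquad \det \delta = t.
\]
So the fiber of $\cE$ at $t = c$ has no cohomology for $c \ne 0$, and has nonzero $H^1$ for $c = 0$.

\begin{lem}\label{lem:jump}
Let $\cE'$ be any $G_0$-equivariant coherent sheaf on $P_\fo$ that is flat over $\fo$ and has generic fiber $\cE_K$. Then $H^1(P, \cE'/t\cE') \ne 0$.
\end{lem}
\begin{proof}
The sheaf $\cE'$ corresponds to an $\fo$-lattice in the fiber of $\cE_K$ at a base point, stable under the Borel subgroup. The six weights of a maximal torus on this fiber are distinct, so the lattice is spanned by weight vectors. Thus $\cE'$ is an extension of $\bigoplus t^{a_i}\cL_i$ by $\bigoplus t^{b_{ij}}\cL_{ij}$, for certain integers $a_i$ and $b_{ij}$.

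Its connecting matrix $\delta'$ is obtained from $\delta$ by multiplying the entry in row $ij$ and column $i$ by $t^{a_i - b_{ij}}$. The entries of $\delta'$ lie in $\fo$, so the diagonal entries give $a_1 \ge b_{12}$, $a_2 \ge b_{23}$ and $a_3 \ge b_{13}$. Therefore
\[
\det \delta' = t^{1 + \sum a_i - \sum b_{ij}}
\]
is not a unit, and $\delta'$ has a nonzero kernel modulo $t$.
\end{proof}

Let $\cL = \cO(2,2,2)$, and put
\[
A = \bigoplus_{n \ge 0} H^0(P,\cL^n), \qquad
M = \bigoplus_{n \ge 1} H^0(\cE \otimes \cL^n), \qquad
X = \Spec (A[t] \oplus M),
\]
where $M$ is an ideal of square zero. The group $G = G_0 \times \Gm^2$ acts on $X$ and fixes $t$. The first $\Gm$ gives the grading by $n$, and the second scales $M$.

Recall that for a graded module over $A$, or over one of its Veronese subalgebras, the local cohomology at the vertex in degree $i+1 \ge 2$ is the sum of the groups $H^i$ of the twists of the associated sheaf. In particular, $A$ is a normal Cohen--Macaulay ring of dimension $4$. The bundles $\cL_i \otimes \cL^n$ and $\cL_{ij} \otimes \cL^n$ have cohomology only in degree $0$ if $n > 0$, and only in degree $3$ if $n < 0$. It follows that $M/(t-c)M$ is the full module of twisted sections of the fiber of $\cE$ at $c$, and that it has depth $4$ at the vertex exactly when $c \ne 0$. Away from the vertex, $M$ is locally free. So $X$ is Cohen--Macaulay except at one point, the vertex of the fiber $t = 0$.

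\begin{lem}\label{lem:chart}
Let $Y \to X$ be proper, equivariant and birational, and an isomorphism over $\{t \ne 0\}$. Then $Y_\fo$ has a $G$-stable affine open subscheme with generic fiber $X_K$ and nonempty closed fiber.
\end{lem}
\begin{proof}
Let $\nu: Y^\nu \to Y$ be the normalization of $Y_{\mathrm{red}}$. The closure in $Y^\nu$ of the set of vertices over $\{t \ne 0\}$ is a section $\tau$ over $\Spec k[t]$, fixed pointwise by $G$.

Let $z \in Y^\nu$ be any $G$-fixed closed point over $t = 0$. By Sumihiro's theorem~\cite{sumihiro}, $z$ has a stable neighborhood that embeds equivariantly in a projective space. As $G$ is linearly reductive, some semi-invariant form vanishes on the boundary of this neighborhood but not at $z$. So $z$ has a stable affine neighborhood $\Omega$. The cone $\Spec A_K$ has two orbits, and the open one is not affine, so $\Omega_K$ is the whole cone. The coordinate ring of $\Omega_\fo$ is therefore a graded subalgebra of $A_K$, and its degree zero part is $\fo$. It follows that $z \in \tau$. It also follows that $\Omega_\fo$ is exactly the set of points of $Y^\nu_\fo$ that flow into $\tau$ under the first $\Gm$.

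Since $G$ is connected and $\nu$ is finite, $\nu^{-1}(\nu(\tau))$ consists of fixed points, so it equals $\tau$. As $\nu$ is proper, a point flows into $\tau$ if and only if its image flows into $\nu(\tau)$. So $\Omega_\fo$ is the full preimage of its image. That image is thus open and stable, and it is affine by Chevalley's theorem on finite surjections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Suppose that $Y$ is as in Lemma~\ref{lem:chart} and is Cohen--Macaulay. Let $\Spec R$ be the open set found there. Since $t$ is a nonzerodivisor on $Y$, we have $R \subset A_K \oplus M_K$. The second $\Gm$ splits $R$ as $A' \oplus M'$. Here $A' \subset A_K$ is a finitely generated graded algebra with $A'_0 = \fo$, and $M' \subset M_K$ is a finite graded $A'$-module. The ring $R/tR$ is Cohen--Macaulay of dimension $4$.

Each $A_n$ is an irreducible $G_0$-module, so $A'_n = t^{\phi(n)} A_n \otimes \fo$ for some integer $\phi(n)$. Choose $e$ such that the Veronese subalgebra $\bigoplus_n A'_{en}$ is generated by $A'_e$. Then $\phi(en) = n\phi(e)$, so after rescaling this subalgebra is $\bigoplus_n A_{en} \otimes \fo$, and its Proj is $P_\fo$. The ring $R$ is finite over it, and $M'' = \bigoplus_n M'_{en}$ is a direct summand of $R$ as a module. Hence $M''/tM''$ has depth $4$ at the vertex.

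The sheaf $\cE'$ on $P_\fo$ associated to $M''$ is equivariant and flat over $\fo$, with generic fiber $\cE_K$. The depth condition gives $H^1(P, \cE'/t\cE') = 0$. This contradicts Lemma~\ref{lem:jump} and proves part~(1).

Finally, suppose that there were a procedure as in part~(2), and let $Y \to X$ be its output. The action and the projection $G \times X \to X$ are both smooth, so the two pull-backs of $Y$ are isomorphic over $G \times X$. This gives a morphism $G \times Y \to Y$ lifting the action on $X$. It is an action, since the axioms hold on the schematically dense open set $\{t \ne 0\}$. This contradicts part~(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{as} P.~N.~Achar and D.~S.~Sage, \emph{Perverse coherent sheaves and the geometry of special pieces in the unipotent variety}, Adv. Math. \textbf{220} (2009), 1265--1296; arXiv:0707.0088.

\bibitem{bm} E.~Bierstone and P.~D.~Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. \textbf{128} (1997), 207--302.

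\bibitem{blr} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{brodmann} M.~Brodmann, \emph{Two types of birational models}, Comment. Math. Helv. \textbf{58} (1983), 388--415.

\bibitem{ces} K.~\v Cesnavi\v cius, \emph{Macaulayfication of Noetherian schemes}, Duke Math. J. \textbf{170} (2021), 1419--1455.

\bibitem{faltings} G.~Faltings, \emph{\"Uber Macaulayfizierung}, Math. Ann. \textbf{238} (1978), 175--192.

\bibitem{gross} P.~Gross, \emph{Tensor generators on schemes and stacks}, Algebr. Geom. \textbf{4} (2017), 501--522.

\bibitem{hr} J.~Hall and D.~Rydh, \emph{Algebraic groups and compact generation of their derived categories of representations}, Indiana Univ. Math. J. \textbf{64} (2015), 1903--1923.

\bibitem{hironaka} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I}, Ann. of Math. \textbf{79} (1964), 109--203.

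\bibitem{honsen} M.~H\o nsen, \emph{A compact moduli space for Cohen--Macaulay curves in projective space}, Ph.D. thesis, MIT, 2004.

\bibitem{dejong} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{jlsy} D.~Juteau, P.~Levy, E.~Sommers, and S.~Yu, \emph{Lusztig's special pieces conjecture}, arXiv:2607.15406.

\bibitem{kawasaki} T.~Kawasaki, \emph{On Macaulayfication of Noetherian schemes}, Trans. Amer. Math. Soc. \textbf{352} (2000), 2517--2552.

\bibitem{kollar} J.~Koll\'ar, \emph{Hulls and husks}, arXiv:0805.0576.

\bibitem{lmb} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem{macbrough} E.~MacBrough, \emph{Normal Macaulayfication}, arXiv:2611.35647.

\bibitem{rg} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

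\bibitem{ry} Z.~Reichstein and B.~Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, Canad. J. Math. \textbf{52} (2000), 1018--1056.

\bibitem{serre} J.-P.~Serre, \emph{Groupes de Grothendieck des sch\'emas en groupes r\'eductifs d\'eploy\'es}, Publ. Math. IH\'ES \textbf{34} (1968), 37--52.

\bibitem{sumihiro} H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974), 1--28.

\bibitem{thomason} R.~W.~Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. \textbf{65} (1987), 16--34.

\bibitem{totaro} B.~Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. \textbf{577} (2004), 1--22.

\end{thebibliography}

\end{document}
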